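\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Quantitative regularity up to rough no-slip boundaries]{Quantitative $L^3$ regularity for the Navier-Stokes equations up to rough no-slip boundaries}
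\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative form of the Escauriaza-Seregin-\v Sver\'ak theorem for the three-dimensional Navier-Stokes equations with the no-slip condition. In the half-space, and in bounded or exterior $C^1$ domains, we show that: (i) a solution whose $L^3$ norm stays below $M$ is bounded up to the wall in terms of $\exp\exp(M^C)$, (ii) near a blow-up time $T^*$, the $L^3$ norm exceeds a power of $\log\log\frac1{T^*-t}$ along a sequence of times. The second statement extends to Reifenberg flat walls, which may be fractal. In the whole space, the bounds have one exponential fewer than those of Tao. The pressure is controlled by a large-scale regularity theory for the Stokes resolvent, modeled on the work of Higaki, Prange and Zhuge on bumpy John domains. The exponential is saved by applying backward uniqueness next to an outermost point of concentration.
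\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the regularity, up to the wall, of solutions to the Navier-Stokes equations
\begin{equation}\tag{NS}\label{NS}
\left\{
\begin{array}{ll}
\partial_tu-\Delta u+\nabla p=-u\cdot\nabla u&\mbox{in}\ \Omega\times(0,T)\\
\nabla\cdot u=0&\mbox{in}\ \Omega\times(0,T)\\
u=0&\mbox{on}\ \partial\Omega\times(0,T).
\end{array}
\right.
\end{equation}
Here $u$ is the velocity, $p$ is the pressure, and the domain $\Omega\subset\R^3$ may be bounded or unbounded. The $L^3$ norm of $u(t)$ is invariant under the scaling of the equations. We show that a bound on this norm controls the solution explicitly (Theorem \ref{thm.A}), and we deduce a blow-up rate (Theorem \ref{thm.B}). The underlying estimate (Theorem \ref{thm.C}) needs the wall to be nearly flat only over a finite range of scales.

Three lines of research lead to these questions.

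First, Escauriaza, Seregin and \v Sver\'ak \cite{ESS} proved that a solution in $\R^3$ cannot become singular while its $L^3$ norm stays bounded. This was extended to flat walls by Seregin \cite{Ser05} and to smooth curved walls by Mikhailov and Shilkin \cite{MS06}. In the same settings, the norm is now known to tend to infinity at a singular time \cite{BS17,AB20}. These proofs use compactness and give no rate.

Second, Tao \cite{Tao} made the theorem quantitative in $\R^3$, with a triple exponential bound and a triple logarithmic blow-up rate. Barker and Prange \cite{BP21} developed a version of his argument in physical space, and Barker \cite{B23} localized the rate at interior points. Palasek \cite{Pal} removed one exponential for axisymmetric flows. None of these works reaches a no-slip wall, where the vorticity has no usable boundary condition and the pressure depends nonlocally on the flow in both space and time. We know of no quantitative form of the theorem at such a wall, even a flat one.

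Third, there is a growing regularity theory for fluids near walls that are not smooth. For \eqref{NS}, boundary $\ep$-regularity was proved by Breit \cite{Breit} and by Wang \cite{Wang} for boundary graphs in $W^{2-1/q,q}$, with $q>\frac{15}4$ and $q>3$ respectively. Such walls are of class $C^{1,\alpha}$. For stationary flows, Higaki, Prange and Zhuge \cite{HPZ} obtained estimates above much rougher walls by working only above a microscopic scale. Their method is our starting point.

\subsection{Statement of the main results}

Our domains are \emph{uniform} and \emph{flat from inside} between two scales $\ep<r_0$; see Subsection \ref{sec.not}. With $\ep=0$ and $r_0=\infty$, this class contains $\R^3$, the half-space and the exterior of any convex body. With $\ep=0$ and a finite $r_0$, it contains all bounded or exterior $C^1$ domains, and all bounded domains that are Reifenberg flat with a small constant. A solution is called \emph{regular} if it is continuous in time with values in $H^1_0(\Omega)^3$.

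\begin{theorema}[Quantitative regularity up to the wall]\label{thm.A}
Let $\Omega$ be $L$-uniform, flat from inside between $0$ and $r_0$, and $L$-Lipschitz at scale $r_0$. Let $M\ge2$, and let $u$ be a regular solution of \eqref{NS} on $[0,T]$ with $\|u(t)\|_{L^3(\Omega)}\le M$ for all $t$. Then
\begin{equation*}
\|u(T)\|_{L^\infty(\Omega)}\le\frac{\exp\exp(M^C)}{\min\{r_0,\sqrt T\}},
\end{equation*}
where $C$ depends only on $L$.
\end{theorema}

In the next two results the wall need not be a graph.

\begin{theorema}[Blow-up rate]\label{thm.B}
Let $\Omega$ be $L$-uniform and flat from inside between $0$ and $r_0$. There is $c>0$, depending only on $L$, such that every regular solution with a finite maximal time of existence $T^*$ satisfies
\begin{equation}\label{e.rate}
\limsup_{t\uparrow T^*}\frac{\|u(t)\|_{L^3(\Omega)}}{\big(\log\log\frac1{T^*-t}\big)^c}=\infty.
\end{equation}
Every weak solution that lies in $L^\infty(0,T;L^3(\Omega))$ is regular on $(0,T]$.
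\end{theorema}

To our knowledge, even the last assertion is new for $C^1$ domains. Both theorems follow from an estimate that uses the $L^3$ norm only at the final time.

\begin{theorema}[Regularity from large-scale flatness]\label{thm.C}
For every $L\ge1$ there are $C\ge1$ and $\gamma\in(0,\frac12)$ with the following property. Let $\Omega$ be $L$-uniform and flat from inside between $\ep$ and $r_0$. Let $M\ge2$, and let $u$ be a regular solution on $[0,T]$ with
\begin{equation}\label{e.M}
\sup_{0\le t\le T}\|u(t)\|_{L^{3,\infty}(\Omega)}\le M.
\end{equation}
Set
\begin{equation*}
r_*=\min\{r_0,\sqrt T\}\exp\Big(-e^{M^C}\big(1+\|u(T)\|_{L^3(\Omega)}^3\big)\Big).
\end{equation*}
If $\ep\le r_*$, then
\begin{equation}\label{e.morrey}
\frac1r\int_{\Omega\cap B_r(x)}|u(T)|^2\le\Big(\frac r{r_*}\Big)^{2\gamma}\qquad\text{for all }x\in\overline\Omega,\ r>0.
\end{equation}
\end{theorema}

The bound \eqref{e.morrey} is subcritical. It holds also for $r<\ep$, although no flatness is assumed at those scales.

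We point out two limitations. Theorems \ref{thm.A} and \ref{thm.B} do not cover convex corners, such as those of a cube. Our proof uses backward uniqueness without a boundary condition, and this fails in narrow cones \cite{LS12}. Also, \eqref{e.rate} concerns an upper limit, as in \cite{Tao}, so it does not contain the results of \cite{BS17,AB20}.

\subsection{Comparison with the closest works}

From Tao \cite{Tao} and Barker and Prange \cite{BP21} we take the overall plan. Concentration at a given scale produces vorticity. Carleman inequalities show that some of it survives until the final time. The contributions of many scales then add up in the $L^3$ norm. The differences are as follows.
\begin{enumerate}
\item Those papers treat $\R^3$. Here the concentration may occur on a no-slip wall.
\item They apply backward uniqueness in an annulus of regularity around the concentration point. The annulus is found by pigeonholing, at a distance exponential in $M$. Here all distances are polynomial in $M$.
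\item As a result, the bound $\exp\exp\exp(M^C)$ of \cite{Tao}, which is the best one we know for general solutions in $\R^3$, becomes $\exp\exp(M^C)$. Similarly, the factor $e^{M^C}$ in Theorem \ref{thm.C} corresponds to a double exponential in \cite{BP21}. The estimates of \cite{BP21} are localized in space, and ours are not.
\end{enumerate}

From \cite{HPZ} we take the method for the linear estimates. The pressure is estimated with a Bogovskii operator in John subdomains. A Meyers estimate shows that a thin strip along the wall carries little energy, and this gives an approximation by a simpler problem at each large scale. An iteration yields regularity down to the microscale, and duality yields bounds on the Green function. The method belongs to the large-scale theory of \cite{AL87,AS16}; see also \cite{Z} for domains that are flat only above a given scale. We change it in two ways.
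\begin{enumerate}
\item The microscale is the viscous length $|\lambda|^{-1/2}$ of the Stokes resolvent, instead of the size of the bumps.
\item The simpler problem is the Neumann problem for the Laplacian in the same rough domain, instead of the Stokes system above a plane.
\end{enumerate}
The Neumann problem for the pressure is also central to the work of Abe and Giga \cite{AG13} in smooth domains. For $L^q$ resolvent estimates in Lipschitz domains, see Shen \cite{Sh12,Sh26}.

\subsection{Strategy of the proofs}

\subsubsection*{\underline{Control of the pressure}}
Above the viscous length, a solution of the resolvent problem is close to a potential flow. The potential is H\"older continuous by the De Giorgi-Nash-Moser theory, and so its gradient is subcritical for the scaling of \eqref{NS}. This leads to an $\ep$-regularity criterion, valid in every uniform domain, whose threshold is a power of $M$.

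\subsubsection*{\underline{The outermost point of concentration}}
Normalize the scale under study to $1$. By \eqref{e.M}, the places where the flow is not small fit into $M^C$ unit balls. We move from one such place to the next, always away from the wall, until none is left ahead. The flow is then small in a region resembling a half-ball of large radius $R$. If the final vorticity is negligible there, backward uniqueness bounds the earlier vorticity near the base of this region by $e^{-\sqrt R}$. But the last point of concentration is next to the base, so unique continuation bounds the same quantity from below by $e^{-M^C}$, independently of $R$. A polynomial $R$ therefore suffices.

\subsection{Notation and definitions}\label{sec.not}

\subsubsection*{\underline{Domains}}
We write $d(x)=\dist(x,\R^3\setminus\Omega)\in[0,\infty]$ and $D_r(x)=\Omega\cap B_r(x)$.

\begin{definition}
A domain $\Omega$ is \emph{$L$-uniform} if any $x,y\in\Omega$ are joined by a curve of length at most $L|x-y|$ on which $d\ge t/L$, where $t$ is the arc length to the nearer endpoint.
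\end{definition}

NTA domains are uniform, and sufficiently flat Reifenberg domains are NTA \cite{KT97}. We call $\Omega$ \emph{$L$-Lipschitz at scale $r_0$} if, in each ball of radius $r_0$ centered on $\partial\Omega$, it coincides after a rotation with the region above an $L$-Lipschitz graph. In the next definition, $\delta$ is a small absolute constant, fixed in Proposition \ref{prop.BU}.

\begin{definition}\label{def.flat}
Let $0\le\ep<r_0\le\infty$. An open set $O$ is \emph{flat between $\ep$ and $r_0$} if for all $y\in\partial O$ and $r\in(\ep,r_0)$ there is a unit vector $e$ such that, within $B_r(y)$,
\begin{equation*}
\{z:(z-y)\cdot e>\delta r\}\subset O\subset\{z:(z-y)\cdot e>-\delta r\}.
\end{equation*}
The domain $\Omega$ is \emph{flat from inside between $\ep$ and $r_0$} if each point of $\overline\Omega$ lies in the closure of such a set $O\subset\Omega$.
\end{definition}

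\subsubsection*{\underline{Solutions}}
Let $V=\{v\in H^1_0(\Omega)^3:\nabla\cdot v=0\}$, let $H$ be its closure in $L^2$, and let $\PP$ be the orthogonal projection onto $H$. The Stokes operator $A$ is the self-adjoint operator in $H$ defined by the Dirichlet form on $V$. We set $S(\tau)=e^{-\tau A}\PP$. A \emph{weak solution} is a function $u\in L^\infty(0,T;H)\cap L^2(0,T;V)$ with $\partial_tu+Au=-u\cdot\nabla u$ in $V'$. It is \emph{regular} on an interval $J$ if $u\in C(J;V)$.

The spectral theorem and the Sobolev inequality give
\begin{equation}\label{e.smoothing}
\|\nabla S(\tau)f\|_2\le C\tau^{-3/4}\|f\|_{3/2},\qquad\|S(\tau)\nabla\cdot F\|_3\le C\tau^{-3/4}\|F\|_2
\end{equation}
in any domain. By the usual contraction argument, each $u_0\in V$ therefore launches a regular solution for a time $c\|\nabla u_0\|_2^{-4}$; compare \cite{Mon06}. At a finite maximal time $T^*$ we have Leray's bound
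\begin{equation}\label{e.leray}
\|\nabla u(t)\|_2^4\ge c\,(T^*-t)^{-1}.
\end{equation}
By Serrin's interior estimates \cite{Serrin}, all spatial derivatives of a regular solution are continuous in $\Omega\times(0,T]$. With $\cL=\partial_t-\Delta$, the vorticity $\omega=\nabla\times u$ is a classical solution of
\begin{equation}\label{e.vort}
\cL\omega=\omega\cdot\nabla u-u\cdot\nabla\omega.
\end{equation}

\subsubsection*{\underline{Norms and constants}}
Vector fields are extended by zero outside $\Omega$. We write
\begin{equation*}
\|g\|_{x,r}=\|g\|_{L^2(D_r(x))},\qquad[g]_\beta=\sup_{x\in\R^3,\,r>0}r^{-1/2-\beta}\|g\|_{L^2(B_r(x))}.
\end{equation*}
The space $H^{-1}$ is the dual of $H^1_0$ normed by $\|\nabla\psi\|_2$. The positive constants $C$, $c$ and $\sigma\le1$ depend only on $L$ and may change between occurrences. Since $M\ge2$, constant factors are absorbed into $M^C$. With the exponent $a\in(0,\frac12)$ of Lemma \ref{lem.geom}, we fix
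\begin{equation*}
\nu=\frac12+\frac a2,\qquad\alpha=\frac a4,\qquad\mu=\frac12+\alpha,\qquad\gamma=\frac\alpha4.
\end{equation*}

\subsection{Organization of the paper}
Section \ref{sec.lin} contains the linear theory, and Section \ref{sec.nl} the $\ep$-regularity criterion. Neither uses flatness. Section \ref{sec.vort} gives upper and lower bounds for the vorticity. The main theorems are proved in Section \ref{sec.proofs}. Appendix \ref{app.geom} collects facts on uniform domains, and Appendix \ref{app.carl} two Carleman lemmas.

\section{Large-scale estimates for the Stokes resolvent}\label{sec.lin}

In this section $\Omega$ is $L$-uniform, $x\in\overline\Omega$, and functions are complex valued. Let $|\arg\lambda|\le\frac{3\pi}4$ and $\ell=|\lambda|^{-1/2}$. For $(f,F)\in L^2(\Omega)$, let $v\in V$ solve
\begin{equation}\label{e.res}
\int_\Omega v\cdot\bar\varphi+\lambda^{-1}\nabla v\cdot\nabla\bar\varphi=\int_\Omega f\cdot\bar\varphi+\ell F\cdot\nabla\bar\varphi,\qquad\varphi\in V.
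\end{equation}
We have $|s_1+\lambda^{-1}s_2|\ge c(s_1+\ell^2s_2)$ for $s_1,s_2\ge0$. Hence the operator $\mathcal R_\lambda:(f,F)\mapsto(v,\ell\nabla v)$ is bounded on $L^2$, uniformly in $\lambda$. Its adjoint is $\mathcal R_{\bar\lambda}$.

\subsection{Approximation by potential flows}

We call $\phi\in H^1(D_r(x))$ \emph{Neumann harmonic} if $\int\nabla\phi\cdot\nabla\xi=0$ for all $\xi\in H^1(\Omega)$ that vanish outside a compact subset of $B_r(x)$. The constant $K$ and the John domains $\Omega_r(x)$ are those of Lemma \ref{lem.geom}.

\begin{lemma}\label{lem.approx}
Let $\ell\le r$, $w\in H$ and $F\in L^2$. Suppose that $w+\nabla\pi=\ell\,\nabla\cdot F$ in $D_{6Kr}(x)$, and let $m=\|(w,F)\|_{x,6Kr}$. Then there is a Neumann harmonic function $\pi_0$ in $D_r(x)$ with
\begin{equation*}
\|\pi-\pi_0\|_{x,r}\le Cr\Big(\frac\ell r\Big)^\sigma m,\qquad\inf_b\|\pi_0-b\|_{x,r}\le Crm,
\end{equation*}
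where $b$ ranges over constants.
\end{lemma}

\begin{proof}
We may assume that $r=1$ and that all functions are real. Let $U=\Omega_4(x)$.

\noindent{\bf Step 1: smoothing at the microscale.}
Let $\{x_i\}$ be a maximal $\ell$-separated subset of $U$. Take a partition of unity $\{\chi_i\}$ on $U$, with $\chi_i$ supported in $B_{2\ell}(x_i)$ and $|\nabla\chi_i|\le C/\ell$. By \eqref{e.bog}, there are constants $b_i$ with
\begin{equation*}
\|\pi-b_i\|_{x_i,2\ell}\le C\ell\|(w,F)\|_{x_i,2K\ell}.
\end{equation*}
Put $\tilde\pi=\sum b_i\chi_i$. In $U$ we have $\pi-\tilde\pi=\sum(\pi-b_i)\chi_i$ and $\nabla\tilde\pi=-\sum(\pi-b_i)\nabla\chi_i$. The balls have bounded overlap, so
\begin{equation}\label{e.pitilde}
\|\pi-\tilde\pi\|_{L^2(U)}+\ell\|\nabla\tilde\pi\|_{L^2(U)}\le C\ell m.
\end{equation}
The field $Z=w+\nabla\tilde\pi=\ell\,\nabla\cdot F+\nabla(\tilde\pi-\pi)$ thus satisfies
\begin{equation}\label{e.Z}
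\|Z\|_{L^2(U)}\le Cm,\qquad\|Z\|_{H^{-1}(U)}\le C\ell m.
\end{equation}

\noindent{\bf Step 2: harmonic replacement.}
Let $\chi\in C_0^\infty(B_2(x))$ equal $1$ on $B_1(x)$. Let $\phi\in H^1(U)$ have mean zero and solve $\int_U\nabla\phi\cdot\nabla\xi=\int_U\chi Z\cdot\nabla\xi$ for all $\xi\in H^1(U)$. Since $w\in H$ is orthogonal to gradients, $\pi_0=\tilde\pi-\phi$ is Neumann harmonic in $D_1(x)$. Also $\|\nabla\pi_0\|_{L^2(U)}\le Cm$, which gives the second estimate. By \eqref{e.pitilde}, it remains to prove $\|\phi\|_{L^2(U)}\le C\ell^\sigma m$.

\noindent{\bf Step 3: the thin strip.}
Let $g\in L^2(U)$ have mean zero and norm one. Let $\xi$ solve $-\Delta\xi=g$ in $U$ with the Neumann condition. Then $\|\nabla\xi\|_{L^2(U)}\le C$ and $\int_U\phi g=\int_U\chi Z\cdot\nabla\xi$.

Write $g=\nabla\cdot\B g$, where $\|\B g\|_6\le C$. The Caccioppoli inequality and the Sobolev-Poincar\'e inequality in $\Omega_{2\rho}(y)$ give
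\begin{equation*}
\|\nabla\xi\|_{y,\rho}\le C\rho^{-1}\|\nabla\xi\|_{L^{6/5}(D_{2K\rho}(y))}+C\|\B g\|_{y,2\rho}
\end{equation*}
whenever $y\in\Omega$ and $B_{2K\rho}(y)\subset B_4(x)$. Any ball that meets $\Omega$ lies in a ball of twice the radius centered in $\Omega$. So Gehring's lemma \cite[Chapter V, Proposition 1.1]{G83} applies to the zero extension of $\nabla\xi$. It gives $\|\nabla\xi\|_{L^{q_0}(D_2(x))}\le C$ for some $q_0>2$.

Let $\kappa=\ell^{1/2}$. Let $\zeta$ be a cut-off function that vanishes where $d\le\kappa$, equals $1$ where $d\ge2\kappa$, and has $|\nabla\zeta|\le C/\kappa$. Interior $H^2$ estimates give $\|\nabla(\chi\zeta\nabla\xi)\|_2\le C/\kappa$. H\"older's inequality and \eqref{e.strip} give $\|\chi(1-\zeta)\nabla\xi\|_2\le C\kappa^\sigma$. By \eqref{e.Z},
\begin{equation*}
\Big|\int_U\phi g\Big|\le Cm\Big(\frac\ell\kappa+\kappa^\sigma\Big)\le Cm\,\ell^{\sigma/2}.\qedhere
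\end{equation*}
\end{proof}

\subsection{Excess decay}

\begin{proposition}\label{prop.LS}
Let $v$ solve \eqref{e.res} with $(f,F)=0$ in $D_R(x)$. Let $0<r\le R$ and $e(r)=\|(v,\ell\nabla v)\|_{x,r}$.
\begin{enumerate}
\item If $\ell\le r$, then $e(r)\le C(r/R)^\nu e(R)$.
\item If $\ell\le R$, then $\|v\|_{x,r}\le C(r/R)^\nu e(R)$.
\item In all cases, $\|v\|_{x,r}\le C(r/R)^\nu\|(f,F)\|_2$.
\end{enumerate}
\end{proposition}

\begin{proof}
There is a pressure with $v+\nabla\pi=\lambda^{-1}\Delta v$ in $D_R(x)$. Test this equation with $\chi^2\bar v$, where $\chi$ is a cut-off function between $B_r(x)$ and $B_{2r}(x)$. After absorbing $\|\chi v\|_2$ and $\ell\|\chi\nabla v\|_2$, we get
\begin{equation*}
e(r)\le\frac Cr\inf_b\|\pi-b\|_{x,2r}+\frac{C\ell}re(2r),\qquad2r\le R.
\end{equation*}
Let $\rho\le R$, $\theta\le1/(12K)$ and $\theta\rho\ge\ell$. Apply Lemma \ref{lem.approx} at radius $\rho/(6K)$, and then \eqref{e.DG} to $\pi_0$. This gives
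\begin{equation*}
e(\theta\rho)\le C\Big(\theta^{1/2+a}+\theta^{-1}\Big(\frac\ell\rho\Big)^\sigma\Big)e(\rho).
\end{equation*}
Since $\nu<\frac12+a$, we can fix $\theta$ and then $C'$ so that $e(\theta\rho)\le\theta^\nu e(\rho)$ for $C'\ell\le\rho\le R$. Iteration and the monotonicity of $e$ prove (i).

For $r\le\ell$, the Sobolev inequality gives $\|v\|_{x,r}\le Cr\|v\|_{L^6(B_\ell(x))}\le C(r/\ell)e(\ell)$. Together with (i) and $\nu<1$, this proves (ii). It also proves (iii) when $R<\ell$, and otherwise (iii) follows from (ii).
\end{proof}

\subsection{Estimates for the Green function}

We fix a test field
\begin{equation}\label{e.psi}
\psi\in H^1_0(D_r(x))^3,\qquad r\|\nabla\psi\|_2\le1,
\end{equation}
and let $v_\lambda$ solve \eqref{e.res} with data $(\psi,0)$. Note that $\|\psi\|_2+r\|\psi\|_6\le C$.

\begin{lemma}\label{lem.gain}
We have $\|v_\lambda-\PP\psi\|_2\le C(\ell/r)^\sigma$.
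\end{lemma}

\begin{proof}
We may assume $\ell\le r$. Let $\|f\|_2=1$, let $v$ solve \eqref{e.res} with parameter $\bar\lambda$ and data $(f,0)$, and put $w=v-\PP f\in H$. Then $\langle f,v_\lambda-\PP\psi\rangle=\langle w,\psi\rangle$, and $w+\nabla\pi=\bar\lambda^{-1}\Delta v$ in all of $\Omega$. For any $R\ge r$, Lemma \ref{lem.approx} at radius $R$ and \eqref{e.DG} give
\begin{equation*}
|\langle w,\psi\rangle|\le\frac Cr\inf_b\|\pi-b\|_{x,r}+\frac{C\ell}r\le C\frac Rr\Big(\frac\ell r\Big)^\sigma+C\Big(\frac rR\Big)^{1/2}.
\end{equation*}
Choose $R/r=(r/\ell)^{\sigma/2}$.
\end{proof}

For $\tau>0$, the sets
\begin{equation*}
\cA_R(\tau)=\{y\in\Omega:R\le|y-x|+r+\sqrt\tau<2R\},\qquad R=r,2r,4r,\dots,
\end{equation*}
partition $\Omega$. The set $\cA_R(\tau)$ lies in $B_{2R}(x)$, and it is empty unless $\tau<4R^2$.

\begin{proposition}\label{prop.green}
Let $g_R(\tau)=\tau^{-1}(\tau/R^2)^\sigma$. Under \eqref{e.psi},
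\begin{equation*}
[1_{\cA_R(\tau)}S(\tau)\psi]_\alpha\le Cr^\mu R^{-2\mu},\qquad[1_{\cA_R(\tau)}S'(\tau)\psi]_\alpha\le Cr^\mu R^{-2\mu}g_R(\tau).
\end{equation*}
\end{proposition}

\begin{proof}
Let $\Gamma$ be the boundary of $\{|\arg\lambda|<\frac{3\pi}4,\ |\lambda|>1/\tau\}$. Then
\begin{equation}\label{e.contour}
S(\tau)\psi=\frac1{2\pi i}\int_\Gamma e^{\lambda\tau}v_\lambda\frac{\dd\lambda}\lambda,\qquad S'(\tau)\psi=\frac1{2\pi i}\int_\Gamma e^{\lambda\tau}v_\lambda\dd\lambda.
\end{equation}
On $\Gamma$ we have $\ell\le\sqrt\tau$. Each power of $|\lambda|\tau$ is integrable against $|e^{\lambda\tau}\dd\lambda/\lambda|$, uniformly in $\tau$. We claim that
\begin{equation}\label{e.twosided}
\|v_\lambda\|_{y,\rho}\le C|\lambda|\tau\Big(\frac{\rho r}{R^2}\Big)^\nu\qquad\text{for }\lambda\in\Gamma,\ y\in\cA_R(\tau),\ \rho\le\frac R8.
\end{equation}

\noindent{\bf Case 1:} $\sqrt\tau\ge R/8$. The energy identity gives $\ell^2\|\nabla v_\lambda\|_2^2\le C\|v_\lambda\|_{x,r}\le Cr\|\nabla v_\lambda\|_2$. Hence $\|v_\lambda\|_{y,\rho}\le C\rho\|\nabla v_\lambda\|_2\le C|\lambda|\rho r$.

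\noindent{\bf Case 2:} $r\ge R/8$. Split $\psi$ into its parts in $B_{2\rho}(y)$ and in the annuli $B_{2^{k+1}\rho}(y)\setminus B_{2^k\rho}(y)$, $k\ge1$. By Proposition \ref{prop.LS} (iii) and $\nu<1$,
\begin{equation*}
\|v_\lambda\|_{y,\rho}\le C\sum_{k\ge0}2^{-k\nu}\min\{2^k\rho/r,1\}\le C(\rho/r)^\nu.
\end{equation*}

\noindent{\bf Case 3:} neither holds. Then $|x-y|\ge3R/4$ and $\ell\le R/8$. The dual form of Proposition \ref{prop.LS} (iii) at $x$ gives $\|(v_\lambda,\ell\nabla v_\lambda)\|_{y,R/4}\le C(r/R)^\nu$. Part (ii) at $y$ supplies the factor $(\rho/R)^\nu$.

This proves \eqref{e.twosided}, and so
\begin{equation*}
\|S(\tau)\psi\|_{y,\rho}+\tau\|S'(\tau)\psi\|_{y,\rho}\le C(\rho r/R^2)^\nu.
\end{equation*}
Since $\int_\Gamma e^{\lambda\tau}\dd\lambda=0$, Lemma \ref{lem.gain} also gives $\tau\|S'(\tau)\psi\|_2\le C(\sqrt\tau/r)^\sigma$. Take the geometric mean of the two bounds for $S'$, with a weight $\theta>0$ on the second such that $\nu(1-\theta)-\sigma\theta\ge\mu$. We obtain
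\begin{equation*}
\tau\|S'(\tau)\psi\|_{y,\rho}\le C(\rho r/R^2)^\mu(\sqrt\tau/R)^{\sigma\theta}.
\end{equation*}
These are the asserted bounds on small balls centered in $\cA_R(\tau)$. The general case follows because $\cA_R(\tau)$ is covered by boundedly many such balls of radius $R/8$.
\end{proof}

\section{Estimates for the nonlinearity and the pressure}\label{sec.nl}

From now on $\Omega$ is $L$-uniform and $u$ is a regular solution satisfying \eqref{e.M}. For $\kappa>0$ and $j=1,2$, this bound gives
\begin{equation}\label{e.weak}
\int_{\{|u(t)|>\kappa\}}|u(t)|^j\le CM^3\kappa^{j-3}.
\end{equation}
Optimizing over $\kappa$, we deduce
\begin{equation}\label{e.weak2}
\|u(t)\|_{x,r}\le CMr^{1/2},\qquad\|u(t)\|_{x,r}^2\le CM^{3/2}\|u(t)\|_{L^1(D_r(x))}^{1/2}.
\end{equation}
We shall also use a known multiplier inequality, whose short proof we recall.

\begin{lemma}\label{lem.trace}
For $0<\beta<1$ and $g\in H^1(\R^3)$, we have $\|gw\|_2\le C_\beta[w]_\beta\|g\|_2^\beta\|\nabla g\|_2^{1-\beta}$.
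\end{lemma}

\begin{proof}
If $f$ is constant on the dyadic cubes of side $\rho$, then $\|fw\|_2\le C\rho^{\beta-1}[w]_\beta\|f\|_2$. Let $g_\rho$ be obtained by averaging $g$ on these cubes. Then $\|g_\rho\|_2\le\|g\|_2$ and $\|g_{\rho/2}-g_\rho\|_2\le C\rho\|\nabla g\|_2$. Summing over the scales below $\rho$ gives $\|gw\|_2\le C[w]_\beta(\rho^{\beta-1}\|g\|_2+\rho^\beta\|\nabla g\|_2)$. Now optimize over $\rho$.
\end{proof}

\subsection{Local energy estimates}

Fix $q\in(1,\frac2{2-\alpha}]$ with $q(1-\sigma)<1$, where $\sigma$ is the exponent in Proposition \ref{prop.green}. Given $x\in\overline\Omega$ and $J=[t_1,t_0]\subset[0,T]$, let $I_r=J\cap[t_0-r^2,t_0]$. Define the scale-invariant quantities
\begin{align*}
U(r)&=r^{-1/2}\sup_{t\in I_r}\|u(t)\|_{x,r},\qquad X(r)=r^{-3/2}\|u\|_{L^2(D_r(x)\times I_r)},\\
E(r)&=U(r)+r^{-1/2}\|\nabla u\|_{L^2(D_r(x)\times I_r)},\\
P(r)&=r^{1/2-2/q}\Big\|\inf_b\|p-b\|_{x,r}+\inf_b\big\||u|^2-b\big\|_{x,r}\Big\|_{L^q(I_r)},
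\end{align*}
and the tail
\begin{equation*}
\cT(r)=\sum_{R=2^jr,\ j\ge1}\Big(\frac rR\Big)^\alpha\Big(U(R)^\alpha E(R)^{2-\alpha}+1_{\{R^2\ge|J|\}}U(R)\Big).
\end{equation*}
Clearly $X\le U\le E$, $E(r)\le2E(2r)$ and $\cT(2r)\le2\cT(r)$.

\begin{lemma}\label{lem.local}
The pressure belongs to $L^q(J;L^2(D_r(x)))$ for every $r>0$. With $\vartheta=2-2/q\in(0,1)$,
\begin{align}
X(r)^2&\le C\cT(r)E(2r),\label{e.X}\\
P(r)&\le C\big(E(Kr)+\cT(r)\big),\label{e.P}\\
E(r)^2&\le C\Big(1_{\{4r^2\ge|J|\}}U(2r)^2+X(2r)^2+P(2r)U(2r)^{1-\vartheta}X(2r)^\vartheta\Big).\label{e.E}
\end{align}
\end{lemma}

\begin{proof}
{\bf Step 1: weak norms.} We first prove
\begin{equation}\label{e.W}
r^{-3/2}\sup_{I_r}\|u\|_{H^{-1}(D_r(x))}+r^{1/2-2/q}\|\partial_tu\|_{L^q(I_r;H^{-1}(D_r(x)))}\le C\cT(r).
\end{equation}
For $\psi$ as in \eqref{e.psi}, Duhamel's formula reads
\begin{equation*}
\langle u(t),\psi\rangle=k_0(t-t_1)-\int_{t_1}^tk(t',t-t')\dd t',
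\end{equation*}
where $k_0(\tau)=\langle u(t_1),S(\tau)\psi\rangle$ and $k(t',\tau)=\langle(u\cdot\nabla u)(t'),S(\tau)\psi\rangle$. Put
\begin{equation*}
N_R(t)=\|u(t)\|_{x,R}^\alpha\big(\|\nabla u(t)\|_{x,R}+R^{-1}\|u(t)\|_{x,R}\big)^{2-\alpha}.
\end{equation*}
By H\"older's inequality,
\begin{equation}\label{e.N}
\|N_R\|_{L^s(I_R)}\le CR^{\alpha-1+2/s}U(R)^\alpha E(R)^{2-\alpha},\qquad1\le s\le q.
\end{equation}
Split $\Omega$ into the sets $\cA_R(\tau)$. Use Proposition \ref{prop.green}, and apply Lemma \ref{lem.trace} to $u$ cut off between $B_{2R}(x)$ and $B_{4R}(x)$. This gives
\begin{align*}
|k(t',\tau)|&\le C\sum_Rr^\mu R^{-2\mu}N_{4R}(t')1_{\{\tau<4R^2\}},\\
|k_0(\tau)|&\le C\sum_R(r/R)^\mu\|u(t_1)\|_{x,2R}1_{\{\tau<4R^2\}}.
\end{align*}
The $\tau$-derivatives obey the same bounds with an extra factor $g_R(\tau)$ in each term. Moreover, $\|g_R\|_{L^s(0,4R^2)}\le CR^{2/s-2}$ for $1\le s\le q$.

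It follows that $k(t',0+)$ exists. By Fubini's theorem, $\langle u(t),\psi\rangle$ is absolutely continuous, with derivative
\begin{equation*}
k_0'(t-t_1)-k(t,0+)-\int_{t_1}^t\partial_\tau k(t',t-t')\dd t'.
\end{equation*}
All the majorants are independent of $\psi$. If $t\in I_r$ and $0\le t-t'<4R^2$, then $t'\in I_{4R}$. For $t'=t_1$ this also forces $(4R)^2\ge|J|$. We now apply \eqref{e.N} and Young's convolution inequality. The scale $R$ contributes at most
\begin{equation*}
C(r/R)^\alpha\big(U(4R)^\alpha E(4R)^{2-\alpha}+1_{\{16R^2\ge|J|\}}U(4R)\big)
\end{equation*}
to the first term of \eqref{e.W}. It contributes at most $(r/R)^{2-2/q}$ times this amount to the second. Summing over $R$ proves \eqref{e.W}.

\noindent{\bf Step 2: velocity and pressure.}
For a cut-off function $\chi$ between $B_r(x)$ and $B_{2r}(x)$, we have $\|\chi u\|_2^2\le\|u\|_{H^{-1}(D_{2r}(x))}\|\nabla(\chi^2u)\|_2$. Integrating in time gives \eqref{e.X}.

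By \eqref{e.W}, the distribution $\Delta u-u\cdot\nabla u-\partial_tu$ lies in $L^q(J;H^{-1}(D_R(x)))$ for all $R$. It annihilates divergence-free test fields, so Lemma \ref{lem.geom} provides the pressure. By \eqref{e.bog} and the Sobolev-Poincar\'e inequality in $B_r(x)$, the integrand in $P(r)$ is at most
\begin{equation*}
C\Big(\|\partial_tu\|_{H^{-1}(D_{Kr}(x))}+\|\nabla u\|_{x,Kr}+\big\||u||\nabla u|\big\|_{L^{6/5}(B_{Kr}(x))}\Big).
\end{equation*}
The last term is bounded by $\|u\|_{L^3(B_{Kr}(x))}\|\nabla u\|_{x,Kr}\le Cr^{1/2-\alpha}N_{Kr}$. Hence \eqref{e.P} follows from \eqref{e.W} and \eqref{e.N}.

\noindent{\bf Step 3: energy.}
Since $u\in C(J;V)$, the bounds just proved allow us to test \eqref{NS} with $\varphi u$, for any smooth $\varphi$ with bounded spatial support. Thus
\begin{equation*}
\frac{\rm d}{{\rm d}t}\int\varphi|u|^2+2\int\varphi|\nabla u|^2=\int|u|^2(\partial_t\varphi+\Delta\varphi)+\int(|u|^2+2p)\,u\cdot\nabla\varphi.
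\end{equation*}
Any function of time may be subtracted from $|u|^2+2p$. Take $\varphi\ge0$ supported in $B_{2r}(x)$ and equal to $1$ on $B_r(x)\times I_r$. If $4r^2<|J|$, let it vanish at time $t_0-4r^2$. Otherwise take it independent of time, and bound the term at $t_1$ using $U(2r)$. Since
\begin{equation*}
\|u\|_{L^{q'}(I_{2r};L^2(D_{2r}(x)))}\le Cr^{1/2+\vartheta}U(2r)^{1-\vartheta}X(2r)^\vartheta,
\end{equation*}
H\"older's inequality gives \eqref{e.E}.
\end{proof}

\begin{lemma}\label{lem.typeI}
For all $x$, $J$ and $r$, we have $E(r)+P(r)\le M^C$.
\end{lemma}

\begin{proof}
Let $E_*$ be the supremum of $E(r)$ over all $x$, $J$ and $r$. It is finite because $u\in C([0,T];V)$. By \eqref{e.weak2} we have $X\le U\le CM$. So \eqref{e.P} and \eqref{e.E} give
\begin{equation*}
E_*^2\le CM\big(M+E_*+M^\alpha E_*^{2-\alpha}\big).
\end{equation*}
Hence $E_*\le CM^{1+1/\alpha}$, and \eqref{e.P} then bounds $P$.
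\end{proof}

\subsection{Iteration}

For $x\in\overline\Omega$ and $r^2\le t\le T$, we measure concentration by
\begin{equation*}
Y(x,t,r)=r^{-4}\int_{t-r^2}^t\int_{D_r(x)}|u|.
\end{equation*}

\begin{proposition}\label{prop.eps}
There is $C_1=C_1(L)$ such that, if $Y=Y(x,t,r)\le M^{-C_1}$, then:
\begin{enumerate}
\item $\rho^{-1/2}\|u(t)\|_{x,\rho}\le(M^C\rho/r)^\gamma$ for all $\rho>0$;
\item if $d(x)\ge r$, then $r^{k+1}|\nabla^ku(x,t)|\le M^CY^c$ for $k=0,1,2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Rescale so that $r=1$, and take $J=[t-1,t]$. By \eqref{e.weak2}, $X(1)\le M^CY^{1/4}$. Then \eqref{e.E} and Lemma \ref{lem.typeI} give
\begin{equation}\label{e.start}
E(\rho)\le M^C\rho^{-1}Y^c,\qquad0<\rho<\tfrac12.
\end{equation}
For such $\rho$ we may also insert \eqref{e.X} and \eqref{e.P} into \eqref{e.E}. The result bounds $E(\rho)^2$ by products of powers of $E(2K\rho)$ and $\cT(\rho)$. Each product has total degree two and contains a positive power of $\cT(\rho)$. By Young's inequality,
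\begin{equation}\label{e.iter}
E(\rho)\le\tfrac12(2K)^{-\gamma}E(2K\rho)+C\cT(\rho),\qquad\cT(\rho)\le\sum_{j\ge1}2^{-j\alpha}E(2^j\rho)^2+CM\rho^\alpha.
\end{equation}

Let $\kappa>0$ be a small constant, and consider the inequality
\begin{equation}\label{e.decay}
E(R)\le\kappa(R/\rho_0)^\gamma.
\end{equation}
By Lemma \ref{lem.typeI}, we can choose $\rho_0=M^{-C}<\frac12$ so that $M\rho_0^\alpha\le\kappa^2$ and \eqref{e.decay} holds for $R\ge\frac12$. By \eqref{e.start}, it then holds for all $R\ge\rho_0$ if $C_1$ is large. Suppose that it holds for all $R\ge2\rho$, where $\rho\le\rho_0$. Since $2\gamma<\alpha$, we get $\cT(\rho)\le C\kappa^2(\rho/\rho_0)^\gamma$. If $\kappa$ is small, \eqref{e.iter} yields \eqref{e.decay} at $R=\rho$. By induction \eqref{e.decay} holds for all $R>0$, which proves (i).

By \eqref{e.P}, we also have $E(\rho_0)+P(\rho_0)\le C\kappa$. Suppose that $d(x)\ge1$. We use the criterion of Vasseur \cite[Theorem 1]{Vas}, a variant of that of \cite{CKN}. It concerns solutions that satisfy the local energy inequality in a unit cylinder. If the norms of $u$ in $L^\infty_tL^2_x$, of $\nabla u$ in $L^2_{t,x}$ and of $p$ in $L^q_tL^1_x$ are below a constant depending on $q>1$, then $|u|\le1$ in a fixed smaller cylinder with the same top center.

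For small $\kappa$ this criterion applies at scale $\rho_0$. Serrin's estimates then give $|\nabla^ku(t)|\le C_k\rho_0^{-k-1}$ in $B_{c\rho_0}(x)$ for all $k$. Interpolating with the bound $\|u(t)\|_{x,\rho_0}\le M^CY^c$ from \eqref{e.start} proves (ii).
\end{proof}

\section{Propagation of the vorticity}\label{sec.vort}

\subsection{A height function}

Flatness enters the argument only through the following lemma.

\begin{lemma}\label{lem.height}
There is an absolute constant $C_0$, independent of $\delta\le\frac1{100}$, with the following property. Let $\Omega$ be flat from inside between $1$ and a sufficiently large finite $r_0$, and let $x_0\in\overline\Omega$. Then there is a $C_0$-Lipschitz function $h\le C_0d$ on $B_{r_0/200}(x_0)$ that is smooth near $\{h\ge C_0\}$ and satisfies there
\begin{equation}\label{e.height}
\tfrac12\le|\nabla h|\le2,\qquad|\nabla^kh|\le C_0\delta h^{1-k}\quad(k=2,3,4).
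\end{equation}
Moreover, $h(x_1)\ge C_0$ at some point with $|x_1-x_0|\le C$.
\end{lemma}

\begin{proof}
Let $O$ be given by Definition \ref{def.flat}, and let $d_O=\dist(\cdot,\R^3\setminus O)\le d$. If $d_O(x_0)\ge r_0/100$, take $h(x)=(x-x_0)\cdot e_3$.

Otherwise take a Whitney partition of unity $\{\chi_i\}$ of $O$. Here $\chi_i$ is supported in $B_{d_i/2}(z_i)$, where $d_i=d_O(z_i)$, and $|\nabla^k\chi_i|\le C_kd_i^{-k}$. Only indices with $d_i\le r_0/25$ matter. If $d_i<1$, let $l_i$ be the constant $d_i$. If $d_i\ge1$, use flatness at radius $10d_i$, at a point of $\partial O$ nearest to $z_i$. This gives an affine function $l_i$ with $|\nabla l_i|=1$ and $|l_i-d_O|\le10\delta d_i$ on $B_{d_i}(z_i)$. Put $h=\sum\chi_il_i$. Then $d_O/2\le h\le2d_O$, and $h$ is Lipschitz with an absolute constant.

Let $d_O(z)\ge2$, and let $z$ lie in the supports of $\chi_i$ and $\chi_j$. Then $|l_i-l_j|\le C\delta d_O(z)$ on $B_{d_O(z)/4}(z)$, and hence $|\nabla(l_i-l_j)|\le C\delta$. Differentiating $h-l_i=\sum_j\chi_j(l_j-l_i)$ gives $|\nabla^k(h-l_i)(z)|\le C\delta d_O(z)^{1-k}$ for $k\le4$. This is \eqref{e.height} when $\delta$ is small. Finally, take $x_1=x_0$ if $d_O(x_0)\ge2C_0$. Otherwise flatness at radius $10C_0$ provides $x_1$.
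\end{proof}

\subsection{Backward uniqueness}

The next proposition is a local, quantitative form of backward uniqueness in a half-space \cite{ESS}. As in \cite{ESS,LS12}, the weight is built from a power of the height with exponent between $1$ and $2$.

\begin{proposition}\label{prop.BU}
There are absolute constants $\delta,\eta\in(0,1)$ and $C_2\ge1$ with the following property. Let $0<\tau_0<T_*\le1$, $\rho_\sharp=C_2/\tau_0$ and $R\ge\rho_\sharp^2$. Let $\rho$ be a $C_0$-Lipschitz function on $B_{C_2R}(x_*)$ that vanishes at $x_*$. Assume that $\rho$ is smooth in $\cF=\{\rho>2C_0\}$ and satisfies \eqref{e.height} there, in place of $h$. Let $\omega$ be smooth in $x$ and $C^1$ in $t$, with
\begin{equation*}
|\omega|+|\nabla\omega|\le1,\qquad|\cL\omega|\le\eta(|\omega|+|\nabla\omega|)\qquad\text{in }\cF\times[-T_*,0].
\end{equation*}
If $\rho(x_\sharp)=\rho_\sharp$ and $|x_\sharp-x_*|\le2\rho_\sharp$, then
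\begin{equation}\label{e.BU}
\int_{-T_*+\tau_0}^0\int_{B_1(x_\sharp)}|\omega|^2+|\nabla\omega|^2\le e^{-\sqrt R}+e^{CR^2}\sup_{B_1(x)\subset\cF}|\omega(x,0)|^2.
\end{equation}
\end{proposition}

\begin{proof}
All constants in this proof are absolute. Take $x_*=0$, write $s=t+T_*\in[0,1]$, and let $b>0$ be small. The weight is
\begin{equation*}
\Phi=bs\big((1+s)R^{1/2}\rho_+^{3/2}-|x|^2\big).
\end{equation*}
We work on the set $\Sigma=\{\Phi\ge\sqrt R\}$. There we put $k=(R/\rho)^{1/2}$ and $\theta=s(1+s)$, so that $s\le\theta\le2s$ and $1\le\theta'\le3$. On $\Sigma$ we have $|x|^2\le2k\rho^2$ and $\rho\le C_0|x|$. Hence
\begin{equation*}
|x|\le4C_0^3R,\qquad k\ge c,\qquad\rho\ge(2b)^{-2/3},\qquad s>0.
\end{equation*}
For small $b$ and large $C_2$, the set $\Sigma$ is therefore compact, and $B_1(x)\subset\cF$ whenever $(x,t)\in\Sigma$.

\noindent{\bf Step 1: the Carleman inequality.}
On $\Sigma$ we have $\partial_t\Phi\le3bk\rho^2$, $\partial_t^2\Phi=2bk\rho^2$, and
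\begin{gather*}
\nabla\Phi=b\theta k\rho\big(\tfrac32\nabla\rho+O(k^{-1/2})\big),\qquad\nabla\partial_t\Phi=b\theta'k\rho\big(\tfrac32\nabla\rho+O(k^{-1/2})\big),\\
\nabla^2\Phi=b\theta k\big(\tfrac34\nabla\rho\otimes\nabla\rho+O(\delta)\big)-2bs\,{\rm Id}.
\end{gather*}
We apply Lemma \ref{lem.carl} with $m=\frac13+C'\delta b\theta k$. For a suitable $C'$ and small $b$, we have $4\nabla^2\Phi+m\,{\rm Id}\ge\frac14{\rm Id}$. Grouped by powers of $b$, the function $Z$ of that lemma is the sum of the following three left-hand sides:
\begin{align*}
\partial_t^2\Phi-\tfrac13\partial_t\Phi&\ge bk\rho^2,\\
4\nabla\Phi\cdot\nabla\partial_t\Phi-\tfrac13|\nabla\Phi|^2-C'\delta b\theta k\,\partial_t\Phi&\ge b^2\theta k^2\rho^2\big(c-C\delta-Ck^{-1/2}\big),\\
4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-C'\delta b\theta k|\nabla\Phi|^2&\ge b^3\theta^3k^3\rho^2\big(c-C\delta-Ck^{-1/2}\big).
\end{align*}
Fix $\delta$ small and $k_0$ large, so that the brackets exceed $c/2$ for $k\ge k_0$. For $k\le k_0$, the last two right-hand sides are $O(b^2k\rho^2)$, and the first absorbs them when $b$ is small. In both cases
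\begin{equation*}
Z\ge c\,(bk+b^2\theta k^2)\rho^2,
\end{equation*}
with $c$ independent of $b$. On the other hand,
\begin{equation*}
|\nabla\Phi|^2\le Cb^2\theta k^2\rho^2,\qquad|Z'|\le C(1+bk+b^2\theta k^2).
\end{equation*}
Both $\rho$ and $bk\rho^2\ge cb^{-1/3}$ are large when $b$ is small. We fix $b$ so that $Z-Z'\ge c(1+|\nabla\Phi|^2)$. For every $w$ supported in $\Sigma$, Lemma \ref{lem.carl} now gives
\begin{equation}\label{e.carl}
c\iint e^{2\Phi}\big(|w|^2+|\nabla w|^2\big)\le\iint e^{2\Phi}|\cL w|^2+e^{CR^2}\sup|w(\cdot,0)|^2.
\end{equation}

\noindent{\bf Step 2: cut-off.}
Let $w=\chi(\Phi-\sqrt R)\,\omega$, where $\chi$ is smooth, vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Then
\begin{equation*}
|\cL w|\le\eta(|w|+|\nabla w|)+R^C1_{\{\sqrt R\le\Phi\le\sqrt R+1\}}.
\end{equation*}
For small $\eta$, the first term is absorbed in \eqref{e.carl}. The second contributes at most $R^Ce^{2\sqrt R}$.

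On $B_1(x_\sharp)\times[-T_*+\tau_0,0]$ we have $\rho\ge\rho_\sharp/2$ and $|x|\le3\rho_\sharp$. If $C_2$ is large, it follows that $\Phi\ge\frac14b\tau_0R^{1/2}\rho_\sharp^{3/2}\ge2\sqrt R$ there. Dividing by $e^{4\sqrt R}$ gives \eqref{e.BU}, because $R\ge C_2^2$ is large.
\end{proof}

\subsection{A lower bound}

Concentration of the velocity, even on the wall, forces vorticity into nearby interior balls.

\begin{proposition}\label{prop.lower}
Let $u$ be regular on $[-2,0]$ and satisfy the bound \eqref{e.M} there. Let $J\subset[-1,0]$ be an interval, let $d(x_\sharp)\ge2$, and assume that for some $\kappa\ge1$,
\begin{equation*}
\int_J\int_{B_{M^\kappa}(x_\sharp)}|u|\ge M^{-\kappa}.
\end{equation*}
Then, with $C$ depending only on $L$ and $\kappa$,
\begin{equation*}
\int_J\int_{B_1(x_\sharp)}|\omega|^2+|\nabla\omega|^2\ge\exp(-M^C).
\end{equation*}
\end{proposition}

\begin{proof}
Take $x_\sharp=0$ and $R_1=M^\kappa$. Constants may depend on $\kappa$.

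\noindent{\bf Step 1: from velocity to vorticity.}
The zero extension of $u(t)$ is a divergence-free field in $H^1(\R^3)$. Let $R_2\ge4R_1$, and let $\chi$ be a cut-off function between $B_{R_2/2}$ and $B_{R_2}$. We recover $\chi u$ from its curl and divergence and use \eqref{e.weak2}, to get
\begin{equation*}
|u(y)|\le C\int_{B_{R_2}}\frac{|\omega(z)|}{|y-z|^2}\dd z+\frac{CM}{R_2},\qquad y\in B_{R_1}.
\end{equation*}
Integrate over $B_{R_1}\times J$, and take for $R_2$ a large power of $M$. Then
\begin{equation}\label{e.L1vort}
\int_J\int_{B_{R_2}}|\omega|\ge M^{-C}.
\end{equation}
With $R_3=10LR_2$, Lemma \ref{lem.typeI} gives
\begin{equation}\label{e.bigenergy}
\int_J\|\nabla u\|_{L^2(B_{R_3})}^2+\|u\|_{L^6(B_{R_3})}^2\le M^C.
\end{equation}
In particular $|J|\ge M^{-C}$.

\noindent{\bf Step 2: an epoch of regularity.}
Divide $J$ into intervals $J_i$ of equal length $\ell^2$, where $\ell$ is small. Call $J_i$ good if its concentric dilate $5J_i$ lies in $J$ and $\int_{5J_i}\|u\|_{L^6(B_{R_3})}^2\le\ell^{3/2}$. By \eqref{e.bigenergy}, the other intervals have total length at most $M^C\ell^{1/2}$. If $J_i$ is good, $t\in3J_i$ and $x\in B_{R_3-1}$, then H\"older's inequality gives $Y(x,t,\ell)\le C\ell^{1/4}$. For $\ell\le M^{-C}$, Proposition \ref{prop.eps} (ii) yields
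\begin{equation}\label{e.epoch}
|u|+|\nabla u|+|\nabla^2u|\le\ell^{-3}\quad\text{in }\big(B_{R_3-1}\cap\{d\ge\ell\}\big)\times3J_i.
\end{equation}

Consider the points of $D_{R_2}(0)\times J$ at which $d<15L\ell$, or whose time lies in no good interval. By \eqref{e.strip}, they form a set of measure at most $M^C\ell^\sigma$. We fix $\ell$, comparable to a large negative power of $M$, so that this set carries less than half of the lower bound in \eqref{e.L1vort}. This is possible by \eqref{e.bigenergy} and the Cauchy-Schwarz inequality. By pigeonholing, there are a good interval $J_i$ and a point $y\in B_{R_2}$ with $d(y)\ge15L\ell$ such that
\begin{equation}\label{e.seed}
\int_{J_i}\int_{B_\ell(y)}|\omega|^2\ge M^{-C}.
\end{equation}

\noindent{\bf Step 3: a chain of balls.}
Join $0$ to $y$ by a curve as in the definition of a uniform domain. To a point of the curve at arc length $t$ from the nearer endpoint, assign the radius $r=\ell+t/(15L)$. Then $d\ge5r$ at that point. Moving along the curve in steps of length $r/2$, we obtain balls $B_{r_j}(y_j)$, $0\le j\le n\le C\log M$, leading from $B_\ell(0)$ to $B_\ell(y)$. They satisfy
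\begin{equation*}
B_{r_{j+1}}(y_{j+1})\subset B_{2r_j}(y_j),\qquad B_{4r_j}(y_j)\subset B_{R_3-1}\cap\{d\ge\ell\}.
\end{equation*}
Let $\mathcal N_j$ be the integral of $|\omega|^2+|\nabla\omega|^2$ over $B_{r_j}(y_j)\times(3-2j/n)J_i$. By \eqref{e.vort} and \eqref{e.epoch}, Lemma \ref{lem.three} applies in each ball after rescaling, with $N=M^C$. Thus $\mathcal N_j\le e^{-\tau}$ implies $\mathcal N_{j+1}\le e^{-\tau/30}$, provided that $\tau\ge M^C$. Since $30^n\le M^C$, the bound \eqref{e.seed} forces $\mathcal N_0\ge\exp(-M^C)$.
\end{proof}

\section{Quantitative regularity}\label{sec.proofs}

\subsection{The outermost point of concentration}

The next proposition shows that each scale of concentration leaves a trace in the distribution function of $u(T)$.

\begin{proposition}\label{prop.key}
Let $\Omega$ and $u$ be as in Theorem \ref{thm.C}. There is $C_3=C_3(L)$ such that the following holds with $\beta=\exp(-M^{C_3})$. Suppose that $\ep\le r\le M^{-C_3}\min\{r_0,\sqrt T\}$ and that $Y(x_0,T,r)>M^{-C_1}$ for some $x_0\in\overline\Omega$. Then
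\begin{equation*}
\big|\{x\in\Omega:|u(x,T)|>\beta/r\}\big|\ge(\beta r)^3.
\end{equation*}
\end{proposition}

\begin{proof}
Rescale so that $r=\frac12$, and move the final time to $0$. The solution is then defined on $[-2,0]$, and $\Omega$ is flat from inside between $1$ and $M^{C_3}/2$. Let $h$ and $x_1$ be given by Lemma \ref{lem.height}. The constant $C_3$ is chosen last.

\noindent{\bf Step 1: counting.}
Call $(x,t)$ \emph{active} if $d(x)\ge1$, $t\in[-1,0]$ and
\begin{equation*}
\big(|u|+|\nabla u|+|\nabla^2u|\big)(x,t)>\eta/2.
\end{equation*}
By Proposition \ref{prop.eps} (ii), an active point satisfies
\begin{equation}\label{e.active}
Y(x,t,\varrho)\ge(\varrho/M)^C\qquad\text{for all }\varrho\le1.
\end{equation}
In particular, the integral of $|u|$ over $B_1(x)\times(-2,0)$ is at least $\kappa=M^{-C}$. At least $\kappa/2$ of it comes from the set where $|u|>\kappa/20$. By \eqref{e.weak}, any family of active points whose positions are $2$-separated has at most $n_0$ elements, where $n_0=CM^3\kappa^{-3}\le M^C$. Set $\tau_0=1/(10n_0)$.

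\noindent{\bf Step 2: selection.}
Let $R\ge(C_2/\tau_0)^2$ be a power of $M$, to be fixed in Step 3. We start from $x_1$ and $T_1=\frac12$. Given $x_n$ and $T_n$, we look for an active point $(x,t)$ with
\begin{equation*}
|x-x_n|<C_2R,\qquad h(x)>h(x_n)+2C_0,\qquad-T_n\le t\le0.
\end{equation*}
If there is one, we set $x_{n+1}=x$ and $T_{n+1}=T_n+2\tau_0$. Otherwise we stop.

The height increases by more than $2C_0$ at each move, so the points $x_n$ are $2$-separated. There are therefore at most $n_0$ moves, and $T_n\le1$ throughout. If $C_3$ is large, all the balls involved lie in the domain of $h$. Let $x_*$ and $T_*$ be the final values, and let $\rho=h-h(x_*)$ on $B_{C_2R}(x_*)$.

With $\cF=\{\rho>2C_0\}$, the set $\cF\times[-T_*,0]$ contains no active point. On $\cF$ we have $d\ge1$ and $\rho\le h$. In view of \eqref{e.vort}, the hypotheses of Proposition \ref{prop.BU} on $\rho$ and $\omega$ hold. Following the gradient flow of $h$ from $x_*$, we find $x_\sharp$ with $\rho(x_\sharp)=\rho_\sharp$ and $|x_\sharp-x_*|\le2\rho_\sharp$. It satisfies $d(x_\sharp)\ge2$.

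\noindent{\bf Step 3: comparison of the two bounds.}
We claim that
\begin{equation*}
\int_{-T_*+\tau_0}^0\int_{B_C(x_*)}|u|\ge M^{-C},
\end{equation*}
with $C$ independent of $R$. If no move was made, this is the hypothesis on $Y(x_0,0,\frac12)$. Otherwise $(x_*,t)$ is active for some $t\ge-T_*+2\tau_0$, and we use \eqref{e.active} with $\varrho=\sqrt{\tau_0}$.

Since $\rho_\sharp\le M^C$, Proposition \ref{prop.lower} bounds the left-hand side of \eqref{e.BU} from below by $\exp(-M^{C_4})$. The constant $C_4$ does not depend on $R$. We now fix $R$ so that also $\sqrt R\ge M^{C_4}+1$. Then \eqref{e.BU} gives a ball $B_1(x)\subset\cF$ with
\begin{equation*}
|\omega(x,0)|\ge\beta_1:=e^{-CR^2}\ge\exp(-M^C).
\end{equation*}
In this ball $|\nabla u|+|\nabla^2u|\le1$ at time $0$. By Taylor's formula, $|u|\ge c\beta_1^2$ at some point within distance $c\beta_1$ of $x$. Hence $|u(\cdot,0)|>c\beta_1^2$ on a ball of radius $c\beta_1^2$. It remains to undo the scaling and take $C_3$ large.
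\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.C}]
Let $r_1=M^{-C_3}\min\{r_0,\sqrt T\}$. Let $\mathcal S$ be the set of $r\in(\ep,r_1)$ with $\sup_xY(x,T,r)>M^{-C_1}$. By Proposition \ref{prop.key} and the substitution $\kappa=\beta/r$,
\begin{equation*}
\|u(T)\|_3^3=3\int_0^\infty\kappa^3\big|\{|u(T)|>\kappa\}\big|\frac{\dd\kappa}\kappa\ge\beta^6\int_{\mathcal S}\frac{\dd r}r.
\end{equation*}
Put $r_2=r_1\exp(-1-\beta^{-6}\|u(T)\|_3^3)$. By taking the constant in the definition of $r_*$ large, we can make $r_2/r_*$ exceed any given power of $M$. In particular $r_2>\ep$, so some $r\in(r_2,r_1)$ lies outside $\mathcal S$. Proposition \ref{prop.eps} (i) applies at this scale for every $x$, and gives \eqref{e.morrey}.
\end{proof}

\subsection{Pointwise bounds and the blow-up rate}

\begin{proof}[Proof of Theorem \ref{thm.A}]
Apply Theorem \ref{thm.C} at each time $t\in[T/2,T]$. This gives $[u(t)]_\gamma\le\bar r^{-\gamma}$, where $\bar r=\min\{r_0,\sqrt T\}/\exp\exp(M^C)$.

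We use the following theorem of Brown and Shen \cite{BrS95}. In a bounded Lipschitz domain of $\R^3$, there is $q_1\in(3,6)$ such that the stationary Stokes problem with data in $W^{-1,q_1}$ is uniquely solvable in $W_0^{1,q_1}$. The exponent and the bound depend only on the Lipschitz character. Let $v\in V$ satisfy $-\Delta v+\nabla\pi=g\in L^2$. Multiply $v$ by a cut-off function and correct the divergence, which lies in $L^6$, with a Bogovskii operator. Since $L^2\subset W^{-1,q_1}$ and $W^{1,q_1}\subset L^\infty$, the theorem and \eqref{e.bog} give
\begin{equation}\label{e.sup}
|v(x)|\le Cr^{-3/2}\big(\|v\|_{x,r}+r\|\nabla v\|_{x,r}+r^2\|g\|_{x,r}\big),\qquad r\le r_0.
\end{equation}

Next split the data of \eqref{e.res} into dyadic annuli around $x$. For $r\ge\ell$, Proposition \ref{prop.LS} (i) and $\frac12+\gamma<\nu$ give
\begin{equation*}
\|\mathcal R_\lambda(f,F)\|_{x,r}\le C\sum_{k\ge0}2^{-k\nu}\|(f,F)\|_{x,2^{k+1}r}\le Cr^{1/2+\gamma}[(f,F)]_\gamma.
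\end{equation*}
Insert this, with $r=\sqrt\tau$, into the contour integrals \eqref{e.contour} for the data $f+\nabla\cdot F$. Then apply \eqref{e.sup} to $v=S(\tau)(f+\nabla\cdot F)$, with $g=-\partial_\tau v$. For $f,F\in L^2$ and $\tau\le r_0^2$, we obtain
\begin{equation}\label{e.Linfty}
\|S(\tau)(f+\nabla\cdot F)\|_\infty\le C\tau^{(\gamma-1)/2}\big([f]_\gamma+\tau^{-1/2}[F]_\gamma\big).
\end{equation}

Let $t_1=T-c\bar r^2$. Starting from $w_0=0$, define
\begin{equation*}
w_{n+1}(t)=S(t-t_1)u(t_1)-\int_{t_1}^tS(t-t')\nabla\cdot(w_n\otimes u)(t')\dd t'.
\end{equation*}
By \eqref{e.smoothing} and $u\in L^\infty_tL^6_x$, this linear Volterra iteration converges in $L^\infty(t_1,T;L^3)$ to its unique fixed point, which is $u$. By \eqref{e.Linfty}, the numbers $y_n=\sup_t(t-t_1)^{(1-\gamma)/2}\|w_n(t)\|_\infty$ satisfy
\begin{equation*}
y_{n+1}\le C\bar r^{-\gamma}\big(1+(T-t_1)^{\gamma/2}y_n\big).
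\end{equation*}
For small $c$, they stay below $2C\bar r^{-\gamma}$. Hence $\|u(T)\|_\infty\le C/\bar r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
Suppose that the upper limit in \eqref{e.rate} is finite. For $t$ close to $T^*$, apply Theorem \ref{thm.C} on $[0,t]$, with $M$ a fixed multiple of $(\log\log\frac1{T^*-t})^c$. If $c$ is small in terms of $L$, we get
\begin{equation*}
[u(t)]_\gamma\le\exp\Big(\big(\log\tfrac1{T^*-t}\big)^{1/2}\Big)
\end{equation*}
for $t$ near $T^*$. At earlier times $[u(t)]_\gamma$ is bounded, since $V\subset L^2\cap L^6$. So $t\mapsto[u(t)]_\gamma$ belongs to $L^{4/\gamma}(0,T^*)$.

Lemma \ref{lem.trace} and the energy identity give $\|u\otimes u\|_2\le C[u]_\gamma\|u(0)\|_2^\gamma\|\nabla u\|_2^{1-\gamma}$. In $V'$ we may write $\nabla\cdot(u\otimes u)=A^{1/2}g$, with $\|g\|_2\le\|u\otimes u\|_2$. A nonnegative self-adjoint operator has maximal $L^4$ regularity in time \cite{dS64}. Therefore, for $T<T^*$,
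\begin{equation*}
\|\nabla u\|_{L^4(0,T;L^2)}\le T^{1/4}\|\nabla u(0)\|_2+C\|u(0)\|_2^\gamma\big\|[u]_\gamma\big\|_{L^{4/\gamma}(0,T^*)}\|\nabla u\|_{L^4(0,T;L^2)}^{1-\gamma}.
\end{equation*}
It follows that $\nabla u\in L^4(0,T^*;L^2)$. This contradicts \eqref{e.leray}, and proves \eqref{e.rate}.

Finally, let $u$ be a weak solution in $L^\infty(0,T;L^3)$. Since $\|u\|_4^4\le C\|u\|_3^2\|\nabla u\|_2^2$, we have $\partial_tu\in L^2(0,T;V')$. So $u\in C([0,T];H)$, and the energy identity holds. For almost every $t$ we have $u(t)\in V$. By weak-strong uniqueness, $u$ agrees with the regular solution starting from $u(t)$ for as long as the latter exists. By \eqref{e.rate}, that solution exists beyond $T$. As $t$ may be arbitrarily small, $u$ is regular on $(0,T]$.
\end{proof}

\appendix

\section{Uniform domains and Bogovskii's operator}\label{app.geom}

\begin{lemma}\label{lem.geom}
Let $\Omega$ be $L$-uniform. There are a power of two $K\ge2$ and an exponent $a\in(0,\frac12)$, depending only on $L$, such that the following holds for $x\in\overline\Omega$ and $r>0$.
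\begin{enumerate}
\item There is a John domain $U=\Omega_r(x)$, with constant depending only on $L$, such that $D_r(x)\subset U\subset D_{Kr}(x)$. Every $g\in L^2(U)$ of mean zero is the divergence of a field $\B g\in H^1_0(U)^3$ with $\|\nabla\B g\|_2\le C\|g\|_2$. Functions of mean zero satisfy $\|\phi\|_{L^2(U)}\le C\|\nabla\phi\|_{L^{6/5}(U)}$.
\item A distribution that lies in $H^{-1}(D_R(x))$ for all $R$, and annihilates the divergence-free fields of each $H^1_0(D_R(x))^3$, is the gradient of a function $\pi$. Moreover,
\begin{equation}\label{e.bog}
\inf_b\|\pi-b\|_{x,r}\le C\|\nabla\pi\|_{H^{-1}(D_{Kr}(x))}.
\end{equation}
\item For $\kappa>0$,
\begin{equation}\label{e.strip}
|\{y\in D_r(x):d(y)<\kappa r\}|\le C\kappa^\sigma r^3.
\end{equation}
\item If $\phi$ is Neumann harmonic in $D_R(x)$ and $r\le R$, then
\begin{equation}\label{e.DG}
\inf_b\|\phi-b\|_{x,r}\le C(r/R)^{3/2+a}\inf_b\|\phi-b\|_{x,R}.
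\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
These facts are known, and we indicate their origin. Let $\varrho=\diam D_r(x)$. Join two points of $D_r(x)$ at distance at least $\varrho/2$ by a curve as in the definition of uniformity. Its midpoint $z$ has $d(z)\ge\varrho/(4L)$. Now join each $y\in D_r(x)$ to $z$ by such a curve $\gamma_y$, parametrized by arc length from $y$. Then $d(\gamma_y(t))\ge ct$. The union of $D_r(x)$ and all the balls $B_{ct}(\gamma_y(t))$ is a John domain with center $z$. In John domains, the operator $\B$ is provided by \cite[Theorem 4.1]{ADM06}, and the Sobolev-Poincar\'e inequality by \cite{Boj}. This is (i), and (ii) follows by duality.

The same construction shows that $D_r(x)$ contains a ball of radius $cr$ when $r\le\diam\Omega$. So $\partial\Omega$ is porous, which gives (iii), and Lebesgue measure on $\Omega$ is doubling. Doubling and the Poincar\'e inequality imply local boundedness and H\"older estimates for Neumann harmonic functions, by Moser's iteration; see \cite[Chapters 2 and 3]{GSC}. This proves (iv) for $R\le\diam\Omega$. For larger $R$, the function $\phi$ is constant.
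\end{proof}

\section{Two Carleman lemmas}\label{app.carl}

The first lemma is the standard commutator computation; compare \cite{ESS,Tao}. For vector fields we apply it to each component.

\begin{lemma}\label{lem.carl}
Let $w$ be smooth in $x$, $C^1$ in $t$, and compactly supported in $\R^3\times(-\infty,0]$. Let $\Phi$ and $m$ be smooth near its support. Put $v=e^\Phi w$, $\Psi=\partial_t\Phi+|\nabla\Phi|^2$, and
\begin{align*}
Z&=\partial_t^2\Phi+4\nabla\Phi\cdot\nabla\partial_t\Phi+4\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-m\Psi,\\
Z'&=\Delta^2\Phi+\tfrac12\Delta m+\tfrac14m^2.
\end{align*}
Then
\begin{equation*}
\iint(4\nabla^2\Phi+m\,{\rm Id})(\nabla v,\nabla v)+(Z-Z')v^2\le\iint e^{2\Phi}|\cL w|^2+\int_{\{t=0\}}\Psi v^2.
\end{equation*}
\end{lemma}

\begin{proof}
We have $e^\Phi\cL w=v_1+v_2$, where $v_1=-\Delta v-\Psi v$ and $v_2=\partial_tv+2\nabla\Phi\cdot\nabla v+v\Delta\Phi$. Integration by parts gives
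\begin{align*}
2\iint v_1v_2={}&\iint4\nabla^2\Phi(\nabla v,\nabla v)+(\partial_t\Psi+2\nabla\Phi\cdot\nabla\Psi-\Delta^2\Phi)v^2\\
&+\int_{\{t=0\}}|\nabla v|^2-\Psi v^2.
\end{align*}
Also,
\begin{equation*}
\iint v_1^2\ge\iint mvv_1-\tfrac14m^2v^2=\iint m|\nabla v|^2-\big(m\Psi+\tfrac12\Delta m+\tfrac14m^2\big)v^2.
\end{equation*}
Add the two relations.
\end{proof}

The second lemma is a three-cylinder inequality, with the dependence on the coefficients and on the time margin made explicit.

\begin{lemma}\label{lem.three}
Let $N\ge2$, let $I$ be an interval of length at most $N$, and let $I'$ be obtained by removing a segment of length $1/N$ from each end. Suppose that
\begin{equation*}
|w|+|\nabla w|\le N,\qquad|\cL w|\le N(|w|+|\nabla w|)\qquad\text{in }B_4\times I.
\end{equation*}
Write $\mathcal N(G)=\iint_G|w|^2+|\nabla w|^2$. There is an absolute constant $C$ such that, for $\tau\ge CN^2$, the bound $\mathcal N(B_1\times I)\le e^{-6\tau}$ implies $\mathcal N(B_2\times I')\le e^{-\tau/4}$.
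\end{lemma}

\begin{proof}
Choose $\theta(t)\in[0,4]$ equal to $0$ on $I'$, equal to $4$ within distance $1/(2N)$ of the ends of $I$, and with $|\theta^{(k)}|\le CN^k$ for $k=1,2$. On $\frac13\le|x|\le4$, take $\Phi=\tau(|x|^{-1}-\theta(t))$ and $m=6\tau|x|^{-3}$. For $\tau\ge CN^2$,
\begin{equation*}
4\nabla^2\Phi+m\,{\rm Id}\ge2\tau|x|^{-3}{\rm Id},\qquad Z-Z'=2\tau^3|x|^{-7}+O(\tau^2N+\tau N^2)\ge c\tau^3.
\end{equation*}
Let $\tilde w=\chi(x)\zeta(t)w$. Here $\chi$ is supported in $\frac13<|x|<4$ and equals $1$ on $\frac12\le|x|\le3$. The function $\zeta$ is supported inside $I$, equals $1$ where $\theta<4$, and has $|\zeta'|\le CN$. By Lemma \ref{lem.carl},
\begin{equation*}
c\tau\iint e^{2\Phi}\big(|\tilde w|^2+|\nabla\tilde w|^2\big)\le\iint e^{2\Phi}|\cL\tilde w|^2.
\end{equation*}
The term $N(|\tilde w|+|\nabla\tilde w|)$ in the bound for $|\cL\tilde w|$ is absorbed on the left. We have $\Phi\le3\tau$ everywhere, $\Phi\le\tau/3$ where $|x|\ge3$ or $\theta=4$, and $\Phi\ge\tau/2$ where $|x|\le2$ and $t\in I'$. Therefore
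\begin{equation*}
e^\tau\mathcal N\big((B_2\setminus B_{1/2})\times I'\big)\le CN^2e^{6\tau}\mathcal N(B_1\times I)+CN^5e^{2\tau/3},
\end{equation*}
and the claim follows.
\end{proof}

\end{document}
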